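# A complete intersection theorem for finite general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of invertible $n\times n$ matrices over $\mathbb F_q$ is $t$-intersecting if any two of its members agree on a $t$-dimensional subspace. The largest such families were known for $n\ge Ct$, where $C$ is an unspecified constant. We determine them for all $n$, $t$ and $q$, apart from eleven cases with $q=2$ and $n\le 9$. They are the cosets of pointwise stabilizers of $t$-spaces and their transposes, with one infinite family of exceptions: for $q=2$ and $t=n-2$, the identity together with all transvections is larger, and is optimal. For $t\ge2$ the proof also treats the groups between $\mathrm{SL}(n,q)$ and $\mathrm{GL}(n,q)$.

## 1. Introduction

Let $1\le t<n$ and put $d=n-t$. A family of $n\times n$ matrices over $\mathbb F_q$ is *$t$-intersecting* if $\operatorname{rk}(A-B)\le d$ for all members $A,B$. The basic examples are the *stars*
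$$\{B:\operatorname{im}(B-A)\subseteq W\},\qquad \{B:\operatorname{row}(B-A)\subseteq U\},\qquad \dim W=\dim U=d .$$
A star of the second kind consists of the matrices that agree with $A$ on a fixed $t$-space. Stars of the first kind are their transposes. Finding the largest $t$-intersecting subsets of $\mathrm{GL}(n,q)$ is the $q$-analogue of the Deza–Frankl problem for permutations.

**Previous results.**

- Among all square matrices, the stars are the only largest families (Huang [H], Tanaka [T]).
- In $\mathrm{GL}(n,q)$, the sharp bound for $t=1$ follows from the existence of Singer cycles; see [ES] for references.
- Ernst and Schmidt [ES] proved that stars are optimal in $\mathrm{GL}(n,q)$ for $n\ge n_0(t)$.
- Ellis, Kindler and Lifshitz [EKL] independently proved this together with uniqueness. They state that their proof also works for $\mathrm{SL}(n,q)$.
- Kelman, Lindzey and Sheinfeld [KLS] extended the range to $n\ge Ct$ using global hypercontractivity. To my knowledge this is the best previous result.

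The papers [EKL] and [KLS] need only the weaker hypothesis $\dim\ker(A-B)\ne t-1$, which we do not treat. For permutations, Keller, Kupavskii, Lifshitz and Sheinfeld [KKLS] recently settled all $t$ for all sufficiently large $n$.

**New results.** We remove the restriction on $t$.

**Theorem 1.** *Let $q$ be a prime power and $1\le t<n$. If $q=2$, assume that $(n,t)$ is not one of the eleven pairs*
$$(n,2)\ \ (4\le n\le 9),\qquad (n,n-3)\ \ (6\le n\le 9),\qquad (7,3).$$
*Let $\mathcal F\subseteq \mathrm{GL}(n,q)$ be $t$-intersecting.*

*(a) If $q=2$, $t=n-2$ and $n\ge5$, then $|\mathcal F|\le 1+(2^n-1)(2^{n-1}-1)$. Equality holds exactly for the translates of the set consisting of the identity and all transvections.*

*(b) In every other case,*
$$|\mathcal F|\le\prod_{i=t}^{n-1}(q^n-q^i).$$
*Equality holds exactly for the nonempty intersections of $\mathrm{GL}(n,q)$ with stars.*

**Theorem 2.** *Let $q\ge3$, $2\le t<n$ and $\mathrm{SL}(n,q)\le G\le \mathrm{GL}(n,q)$, with $(G,t)\ne(\mathrm{SL}(4,3),2)$. The largest $t$-intersecting subsets of $G$ are exactly the nonempty intersections of $G$ with stars.*

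In the excluded cases our estimates are too weak, and we make no claim about them.

**Method.** Filmus and Lindzey [FL] prove uniqueness in Erdős–Ko–Rado theorems by combining spectral information with the study of adjacent elements. They explain why their argument does not reach $\mathrm{GL}(n,q)$, and they ask about $t$-intersection. We use the same two ingredients in a different way. As in [EKL] and [KLS], we work in the space of all matrices.

An operator built from Delsarte's rank-metric codes shows that members of a large family have many neighbours in the family (Section 3). An orthogonality relation between the neighbourhoods of two members at distance $d$ shows that, unless the family lies in a star, almost all members have few neighbours (Section 4). For $q\ge3$ these two facts contradict each other. For $q=2$ we must also count the singular matrices that can be added to the family.

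## 2. Preliminaries

Let $M$ be the space of $n\times n$ matrices, with distance $\operatorname{rk}(A-B)$. Two matrices are *neighbours* if their distance is $1$, and *far* if it is exactly $d$. The letter $u$ denotes a column vector and $v$ a row vector. Put
$$[k]=\frac{q^k-1}{q-1},\qquad \gamma_k=\prod_{j=1}^k(1-q^{-j}),\qquad N=q^{nd},\qquad z=q^{-n},\qquad x=q^{-t}.$$
We use that $\gamma_\infty>0.2887$ for $q=2$ and $\gamma_\infty>0.56$ for $q\ge3$.

Throughout, $G=\{A:\det A\in\Delta\}$ for a subgroup $\Delta\le\mathbb F_q^*$, and $g=|\Delta|/q\ge 1/q$. A star that meets $G$ does so in
$$\sigma=gq^n\prod_{j=2}^d(q^n-q^{n-j})=\alpha N$$
elements, where $\alpha=g\prod_{j=2}^d(1-q^{-j})$.

The *left line* through $A$ with direction $u\neq0$ is the set of matrices $A+uv$ with $v$ arbitrary. *Right lines* are defined by fixing $v\ne0$ instead. We use three elementary facts.

- **(F1)** $\operatorname{rk}(X+uv)=\operatorname{rk}X+1$ if and only if $u\notin\operatorname{im}X$ and $v\notin\operatorname{row}X$.
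- **(F2)** A set of matrices of any fixed shape with diameter at most $1$ lies on a line. Indeed, translate it to contain $0$. By (F1), any two nonzero members share their image or their row space. Hence all share the image, or all share the row space.
- **(F3)** A line contains either no invertible matrix or exactly $gq^n$ elements of $G$. This follows from $\det(A+uv)=(1+vA^{-1}u)\det A$.

Facts (F2) and (F3) prove both theorems for $d=1$.

### The case $t=1$ of Theorem 1

Let $n\ge3$. A Singer subgroup acts regularly on the nonzero vectors, so $\mathcal F$ meets each of its cosets at most once. This gives the bound.

Suppose equality holds. Distinct scalar multiples of an invertible matrix agree on no nonzero vector, so $\mathcal F$ injects into $\mathrm{PGL}(n,q)$. The image has the size of a point stabilizer, and any two of its elements agree on a projective point. By Meagher and Spiga [MS] for $n=3$ and Spiga [S] for $n\ge4$, such a set is a coset of the stabilizer of a point or of a hyperplane.

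After transposing and translating, we therefore have $\mathcal F=\{\lambda(h)h:h\in H\}$, where $H$ is the stabilizer of a vector $w\neq0$ and $\lambda:H\to\mathbb F_q^*$. We must show that $\lambda$ is constant, so assume $q\ge3$.

If $k\in H$ induces a Singer cycle on $\mathbb F_q^n/\langle w\rangle$, then all eigenvectors of $k$ lie in $\langle w\rangle$. Hence $\lambda(hk)=\lambda(h)$ for all $h$. The Singer cycles generate a noncentral normal subgroup of $\mathrm{GL}(n-1,q)$ on which the determinant is surjective, and the only such subgroup is the whole group. So the elements $k$ generate $H$, and $\lambda$ is constant. ∎

### Full lines

From now on $t,d\ge2$. Let $\mathcal F\subseteq G$ be $t$-intersecting. Fix an inclusion-maximal set $\mathcal A\subseteq M$ of diameter at most $d$ that contains $\mathcal F$. A line is *full* if it is contained in $\mathcal A$. For $A\in\mathcal A$ put
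$$W(A)=\bigcap_B\operatorname{im}(B-A),\qquad U(A)=\bigcap_B\operatorname{row}(B-A),$$
where $B$ runs over the members of $\mathcal A$ far from $A$. An empty intersection is the whole space.

**Lemma 3.** *The left line through $A\in\mathcal A$ with direction $u$ is full if $u\in W(A)$. Otherwise it contains at most $q^d$ points of $\mathcal A$. The same holds for right lines and $U(A)$.*

*Proof.* Let $u\in W(A)$. If $B\in\mathcal A$ is far from $A$, then $\operatorname{im}(B-A-uv)\subseteq\operatorname{im}(B-A)$. All other $B\in\mathcal A$ are within distance $d$ of $A+uv$ by the triangle inequality. By maximality, the line is full.

If $u\notin\operatorname{im}(B-A)$ for some far $B$, then $A+uv\in\mathcal A$ forces $v\in\operatorname{row}(B-A)$, by (F1). ∎

## 3. Spectral inequalities

Fix a nontrivial additive character $\psi$ of $\mathbb F_q$. The functions $\chi_Y(A)=\psi(\operatorname{tr}AY)$, for $Y\in M$, form an orthogonal basis of $\mathbb C^M$.

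**Lemma 4.** *For $2\le r<n$ there is a real symmetric matrix $\Theta_r$, indexed by $M$, with the following properties.*

*(i) The entry $\Theta_r(A,B)$ equals $q^{-nr}$ at distance at most $r$. At distance $r+1$ it equals $q^{-nr}(1-1/\tau_r)$, where $\tau_r=\prod_{i=1}^r(1-q^{i-n})$.*

*(ii) Each $\chi_Y$ is an eigenvector, and its eigenvalue $\theta_r(s)$ depends only on $s=\dim\ker Y$. If $s\ge r$, then $\theta_r(s)=1$. If $e=r-s\ge1$, then*
$$0\le(-1)^e\theta_r(s)\le \frac{q^{-se}\,\gamma_s}{\gamma_\infty\prod_{i=1}^e(q^i-1)}.\tag{1}$$

*(iii) All eigenvalues lie in $[-1,1]$.*

*Proof.* By Delsarte [D], there is a subspace $\mathcal C\le M$ of dimension $n(n-r)$ with two properties: its nonzero elements have rank greater than $r$, and the nonzero elements of its trace dual $\mathcal C^\perp$ have rank greater than $n-r$. Multiply $\mathcal C$ on both sides by independent uniformly random invertible matrices, and define
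$$\Theta_r(A,B)=\mathbf 1[A=B]+q^{-nr}-\Pr(A-B\in\mathcal C).$$
The probability depends only on $\operatorname{rk}(A-B)$.

(i) The first statement is clear. Restricting elements of $\mathcal C$ to a fixed $(n-r)$-space is injective, hence bijective by counting. So exactly $q^n-1$ elements of $\mathcal C$ have a given $(n-r-1)$-space as kernel. There are $\prod_{i=0}^r(q^n-q^i)$ matrices with that kernel. The probability at rank $r+1$ is therefore $q^{-nr}/\tau_r$.

(ii) The eigenvalue of $\chi_0$ is $1$. For $Y\ne0$ the eigenvalue is $1-|\mathcal C|\Pr(Y\in\mathcal C^\perp)$. This is at most $1$, and it equals $1$ if $s\ge r$.

Let $s<r$ and $m=n-s$, so $m>e$. As in (i), exactly $q^{n\max(r-j,0)}$ elements of $\mathcal C^\perp$ vanish on a given $j$-space. The number of all matrices with a given $s$-space as kernel is $q^{nm}\pi$, where $\pi=\gamma_n/\gamma_s$. Möbius inversion in the subspace lattice gives
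$$(1-\theta_r(s))\,\pi=\sum_{i=0}^m(-1)^i c_i\,q^{-n\min(i,e)},\qquad c_i=q^{\binom i2}{m\brack i}_q .$$
Put $y_i=c_iq^{-ni}$. The $q$-binomial theorem gives $\pi=\sum_i(-1)^iy_i$. The $q$-Pascal rule gives $\sum_{i\ge e}(-1)^ic_i=(-1)^ec_e[e]/[m]$. Hence
$$(-1)^e\theta_r(s)\,\pi=\Big(1-\frac{[e]}{[m]}\Big)y_e-y_{e+1}+y_{e+2}-\cdots .$$
Now $[e]/[m]\le\frac12$ and $y_{i+1}/y_i\le q^{-s}/(q^{i+1}-1)$, which is at most $\frac13$ for $i\ge1$. So the right side lies in $[0,y_e]$. The same ratio bound gives $y_e\le q^{-se}/\prod_{i\le e}(q^i-1)$, which proves (1).

(iii) We have seen that all eigenvalues are at most $1$. A negative eigenvalue has $e$ odd. Since $r\ge2$, this forces $s\ge1$ or $e\ge3$. In both cases the right side of (1) is less than $1$. ∎

Put $\varepsilon=0.165$ if $(q,d)=(2,4)$, and $\varepsilon=0.011$ otherwise. Let
$$c=\frac1{q-1}+\varepsilon,\qquad \tau=\tau_{d-1}\ge1-2^{-t}.$$

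**Proposition 5.** *Let $d\ge3$.*

*(a) A set of diameter at most $d-1$ has at most $zN$ elements.*

*(b) For $\mathcal P,\mathcal Q\subseteq\mathcal A$, the number of far pairs in $\mathcal P\times\mathcal Q$ is at least*
$$\tau\Big(|\mathcal P||\mathcal Q|-zN\sqrt{|\mathcal P||\mathcal Q|}\Big).$$

*(c) Let $\mathcal P\subseteq\mathcal A$, and let $\deg_{\mathcal P}(A)$ be the number of neighbours of $A$ in $\mathcal P$. If $\ell(A)\ge c+z\deg_{\mathcal P}(A)$ for all $A\in\mathcal P$, then*
$$\sum_{A\in\mathcal P}\frac1{\ell(A)}\le\frac N{[d]}.$$

*Proof.* Let $f_0$ be the number of far pairs in $\mathcal P\times\mathcal Q$. Lemma 4 gives
$$\frac{|\mathcal P||\mathcal Q|-f_0/\tau}{zN}=\langle 1_{\mathcal P},\Theta_{d-1}1_{\mathcal Q}\rangle\le\sqrt{|\mathcal P||\mathcal Q|}.$$
This is (b). The same computation with $\mathcal P=\mathcal Q$ any set of diameter at most $d-1$ gives (a).

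For (c), we first show that
$$[d]\,\theta_d(s)\le[s]+\varepsilon\qquad(0\le s\le n).\tag{2}$$
This is clear unless $e=d-s$ is positive and even, so assume that it is.

If $s=0$, then $d\ge4$ is even, and (1) bounds the left side by
$$\frac{1}{(q-1)\gamma_\infty\prod_{i=1}^{d-1}(q^i-1)}\le\varepsilon .$$
If $s\ge1$, then $[d]/[s]\le q^e/(1-q^{-s})$, so
$$\frac{[d]\theta_d(s)}{[s]}\le\frac{q^{-(s-1)e}}{\gamma_\infty\prod_{i=1}^e(q^i-1)}.$$
This is at most $1$ unless $(q,s,e)=(2,1,2)$. In that case (1) gives $7\theta_3(1)\le 7/(24\gamma_\infty)<1.011$. This proves (2).

Let $\Gamma$ be the adjacency matrix of the neighbour relation on $M$. Summing over the $[n]$ left lines through $0$ shows that its eigenvalue on $\chi_Y$ is $q^n[s]-[n]$. Since $z[n]<1/(q-1)$, inequality (2) shows that $z\Gamma+cI-[d]\Theta_d$ is positive semidefinite.

Let $f=1/\ell$ on $\mathcal P$ and $f=0$ elsewhere, and put $T=\sum_A f(A)$. Using $2f(A)f(B)\le f(A)^2+f(B)^2$, we get
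$$\frac{[d]T^2}N=[d]\langle f,\Theta_df\rangle\le\sum_{A\in\mathcal P}f(A)^2\big(c+z\deg_{\mathcal P}(A)\big)\le T .\qquad∎$$

## 4. Local structure of a counterexample

In Sections 4–6 we have $d\ge3$ and $t\ge2$. We assume that
$$|\mathcal F|\ge\sigma\quad\text{and}\quad\mathcal F\text{ is contained in no star.}\tag{$*$}$$
To prove the theorems for these parameters, it suffices to contradict $(*)$.

**Lemma 6.** *Every star $S$ satisfies $|\mathcal F\cap S|\le\rho\sigma$, where $\rho=\frac23$ for $t=2$ and $\rho=\frac38$ for $t\ge3$.*

*Proof.* After transposing and multiplying by an element of $\mathrm{SL}(n,q)$, we may assume that $S$ prescribes the first $t$ rows. We may also assume that these rows are independent. Choose $C\in\mathcal F\setminus S$. One of the first $t$ rows of $A-C$ is a nonzero vector $y$, the same for every $A\in S$.

Choose a uniformly random $A\in S\cap G$ row by row. We ask that $y$ and the newly chosen rows of $A-C$ remain independent. When $j$ rows are left to choose, this forbids $q^{d-j+1}$ vectors.

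For $j\ge2$ there are $q^n-q^{n-j}$ choices, so the step fails with probability at most $q^{1-t}/(q^j-1)$. For $j=1$ there are $gq^n\ge q^{n-1}$ choices, so it fails with probability at most $q^{1-t}$. Since $\sum_{j\ge2}1/(q^j-1)\le\frac23$, all steps succeed with probability at least
$$(1-q^{1-t})\big(1-\tfrac23q^{1-t}\big)\ge1-\rho .$$
In that event $\operatorname{rk}(A-C)>d$, so $A\notin\mathcal F$. ∎

Let $\mathcal E$ be the set of $A\in\mathcal A$ with $\dim W(A)\ge d$ or $\dim U(A)\ge d$.

**Lemma 7.** *We have $|\mathcal E|\le Kz^2N/\alpha$, where $K=81$ for $t=2$ and $K=49/16$ for $t\ge3$.*

*Proof.* For $A\in\mathcal E$, all members of $\mathcal A$ far from $A$ lie in one star. By Lemma 6, there are at most $\rho|\mathcal E||\mathcal F|$ far pairs in $\mathcal E\times\mathcal F$. Proposition 5(b) then gives
$$|\mathcal E||\mathcal F|\le \frac{z^2N^2}{(1-\rho/\tau)^2}.$$
Finally $|\mathcal F|\ge\alpha N$, and $\rho/\tau$ is at most $\frac89$ for $t=2$ and at most $\frac37$ for $t\ge3$. ∎

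Now let $A,B\in\mathcal A$ be far, and put $X=B-A$. Define
$$W_{A,B}=\operatorname{span}\{u: A+uv\in\mathcal A\text{ for some }v\notin\operatorname{row}X\},$$
$$U_{A,B}=\operatorname{span}\{v: A+uv\in\mathcal A\text{ for some }u\notin\operatorname{im}X\}.$$
By Lemma 3 and (F1),
$$W(A)\subseteq W_{A,B}\subseteq\operatorname{im}X,\qquad U(A)\subseteq U_{A,B}\subseteq\operatorname{row}X .$$

**Lemma 8 (orthogonality).** $\dim W_{A,B}+\dim U_{B,A}\le d$.

*Proof.* The formula $\langle Xw,v\rangle=vw$ defines a nondegenerate pairing between $\operatorname{im}X$ and $\operatorname{row}X$. We show that $W_{A,B}$ and $U_{B,A}$ are orthogonal under it.

Let $A+uv\in\mathcal A$ with $v\notin\operatorname{row}X$, and let $B+u'v'\in\mathcal A$ with $u'\notin\operatorname{im}X$. Suppose that $\langle u,v'\rangle\ne0$, and take $w\in\ker(X+u'v'-uv)$.

Since $u\in\operatorname{im}X$ and $u'\notin\operatorname{im}X$, we get $v'w=0$ and $Xw=(vw)u$. Thus $0=v'w=(vw)\langle u,v'\rangle$, so $vw=0$ and $Xw=0$. The kernel is therefore contained in $\ker X\cap\ker v$, which has dimension $t-1$. This contradicts the bound on the diameter of $\mathcal A$. ∎

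Call $A\in\mathcal A$ *good* if $\dim W_{A,B}+\dim U_{A,B}\le d$ for some far $B\in\mathcal A$. Let $\mathcal B$ be the set of points of $\mathcal A$ that are not good. Applying Lemma 8 to $(A,B)$ and to $(B,A)$ shows that every far pair contains a good point. So $\mathcal B$ has diameter at most $d-1$, and
$$|\mathcal B|\le zN.\tag{3}$$

Put $\mathcal R=\mathcal A\setminus(\mathcal B\cup\mathcal E)$ and $L=[d]+[\lfloor d/2\rfloor]$. Let $h(A)$ be the number of full lines through $A$.

**Lemma 9.** *Let $A\in\mathcal R$. Then $\dim W(A)$ and $\dim U(A)$ are at most $d-1$ and have sum at most $d$. Consequently $h(A)\le[d-1]+1$. Moreover,*
$$z\deg_{\mathcal A}(A)\le xL+(1-x)h(A),\qquad z\deg_{\mathcal F}(A)\le xL+(g-x)h(A).$$

*Proof.* The dimension bounds follow from the definitions. The bound on $h(A)=[\dim W(A)]+[\dim U(A)]$ follows by convexity.

Let $B$ witness that $A$ is good. By symmetry we may assume $\dim U_{A,B}\le d/2$. Every neighbour of $A$ in $\mathcal A$ lies on a left line through $A$ with direction in $\operatorname{im}(B-A)$, or on a right line through $A$ with direction in $U_{A,B}$. These are at most $L$ lines, and they include all full lines through $A$.

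A full line has $q^n$ points, of which at most $gq^n$ are in $\mathcal F$. Any other line has at most $q^d=xq^n$ points of $\mathcal A$. ∎

## 5. The case $d\ge3$, $q\ge3$

Here $n\ge5$, so $z/g\le1/81$. Also $\alpha/g\ge 1-\sum_{j\ge2}3^{-j}=5/6$. By (3) and Lemma 7,
$$\frac{|\mathcal F\cap\mathcal R|}{gN}\ge\frac56-\frac1{81}-\frac65\cdot\frac1{81}>0.8 .$$

On the other hand, $x/g\le\frac13$. By Lemma 9, we may apply Proposition 5(c) to $\mathcal F\cap\mathcal R$ with the constant function $\ell=c+xL+(g-x)([d-1]+1)$. This gives
$$\frac{|\mathcal F\cap\mathcal R|}{gN}\le\frac{c}{g[d]}+\frac xg\cdot\frac L{[d]}+\Big(1-\frac xg\Big)\frac{[d-1]+1}{[d]}.$$
For $q,d\ge3$ we have
$$\frac c{g[d]}\le0.511\cdot\frac3{13}<0.12,\qquad \frac L{[d]}\le\frac{10}9,\qquad\frac{[d-1]+1}{[d]}\le\frac5{13}.$$
So the upper bound is at most $0.12+\frac13\cdot\frac{10}9+\frac23\cdot\frac5{13}<0.75$. This contradiction refutes $(*)$. ∎

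## 6. The case $d\ge3$, $q=2$

Now $G=\mathrm{GL}(n,2)$ and $\alpha=\gamma_d$. Put
$$a=1+\varepsilon+xL,\qquad \ell^*=a+(1-x)2^{d-1},\qquad b=2^{d-2}+1 .$$
For $A\in\mathcal R$ let $\ell(A)=a+(1-x)h(A)$. By Lemma 9 we have $\ell(A)\le\ell^*$, and Proposition 5(c) applies to $\mathcal R$. Let $\mathcal R_0$ and $\mathcal B_0$ be the sets of singular matrices in $\mathcal R$ and $\mathcal B$. Then
$$\frac N{[d]}\ge\sum_{A\in\mathcal F\cap\mathcal R}\frac1{\ell(A)}+\frac{|\mathcal R_0|}{\ell^*}.\tag{4}$$

**Counting singular matrices.** Consider the full lines that meet $G$. By (F3), each has equally many singular and invertible points.

A singular point $C$ on such a line has rank $n-1$. By (F1), the direction of the line lies in $W(C)\setminus\operatorname{im}C$ or in $U(C)\setminus\operatorname{row}C$. At most half of the vectors of a subspace lie outside a given hyperplane. So the number of these lines through $C$ is

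- at most $b$ if $C\in\mathcal R$, by Lemma 9;
- at most $2^{d-1}<2b$ if $C\notin\mathcal E$;
- at most $2^n$ in all cases.

Counting incidences gives
$$\sum_{A\in\mathcal F\cap\mathcal R}h(A)\le b|\mathcal R_0|+2b|\mathcal B_0|+2^n|\mathcal E|.\tag{5}$$

Define
$$\Omega=\gamma_d[d]\min_{0\le h\le2^{d-1}}\Big(\frac1{a+(1-x)h}+\frac h{b\ell^*}\Big).$$
Since $L\ge2^{d-1}$, we have $\ell^*\ge2^{d-1}$, and so $[d]/\ell^*\le2$. Substituting (5) into (4) yields
$$1\ge\Omega\,\frac{|\mathcal F\cap\mathcal R|}{\gamma_dN}-\frac{4|\mathcal B_0|+2^{n+1}|\mathcal E|/b}N .$$

Suppose that $\Omega\ge1+\delta$ for some $0<\delta\le0.05$. Then $(1+\delta)/\gamma_d<4$. We also have $|\mathcal F\cap\mathcal R|\ge\gamma_dN-|\mathcal B\cap\mathcal F|-|\mathcal E|$, and $|\mathcal B\cap\mathcal F|+|\mathcal B_0|\le zN$ by (3). It follows that
$$\delta\le4z+\Big(4+\frac{2^{n+1}}b\Big)\frac{|\mathcal E|}N .$$
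Lemma 7 now gives two bounds.

- If $t=2$ and $n\ge10$, then $b>2^{n-4}$ and $|\mathcal E|/N\le281z^2$. Hence $\delta\le4z+36\cdot281z^2<0.014$.
- If $t\ge3$ and $n\ge8$, then $b\ge3$ and $|\mathcal E|/N\le11z^2$. Hence $\delta\le12z$. This is less than $0.047$, and less than $0.012$ when $n\ge10$.

So we have a contradiction if $n\ge10$ and $\Omega\ge1.015$. We also have one if $t\ge3$, $n\ge8$ and $\Omega\ge1.05$.

**Estimating $\Omega$.** We have $a+(1-x)h=1+\varepsilon+h+x(L-h)$ with $L\ge h$, so $\Omega$ decreases as $x$ increases. For fixed $x$, the minimum also decreases as $a$ or $b$ increases.

Suppose $a\le2^d\bar a$ and $b\le2^d\bar b$. The AM–GM inequality gives
$$\Omega\ge\beta_d\Big(\frac2{\sqrt\mu}-\frac{\bar a}\mu\Big),\qquad \mu=(1-x)\,\bar b\,\Big(\bar a+\frac{1-x}2\Big),\qquad\beta_d=\gamma_d(1-2^{-d}).$$
The sequence $\beta_d$ is increasing, with $\beta_3>0.2871$ and $\beta_5>0.2886$. For $d\ge5$ and fixed $x\le\frac14$, both $b/2^d$ and
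$$\frac a{2^d}=x+\frac{1.011-2x+x\,2^{\lfloor d/2\rfloor}}{2^d}$$
decrease with $d$. In each range below it therefore suffices to use the largest $x$ and the smallest $d$.

| Range | $x$ | $\bar a$ | $\bar b$ | $\beta_d>$ | $\Omega>$ |
|---|---|---|---|---|---|
| $d=3,\ t\ge7$ | $1/128$ | $0.1342$ | $3/8$ | $0.2871$ | $1.021$ |
| $d=4,\ t\ge4$ | $1/16$ | $0.1432$ | $5/16$ | $0.2871$ | $1.12$ |
| $d\ge5,\ t\ge3$ | $1/8$ | $0.1645$ | $9/32$ | $0.2871$ | $1.17$ |
| $d\ge8,\ t=2$ | $1/4$ | $0.2677$ | $65/256$ | $0.2886$ | $1.018$ |

The first and last rows have $n\ge10$. The middle rows have $t\ge3$ and $n\ge8$. Each row thus contradicts $(*)$. Together the rows cover all pairs with $d\ge3$ and $t\ge2$ allowed in Theorem 1. ∎

## 7. The case $d=2$

Here $n\ge4$. Besides stars, there are two further natural sets of diameter $2$:

- a *ball* $\{A:\operatorname{rk}(A-Z)\le1\}$;
- a *cross* $\{Z+uv'+u'v\}$, where $u,v\ne0$ are fixed and $u',v'$ vary.

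Recall that $\sigma=gq^n(q^n-q^{n-2})$. A cross is a union of $q^{n-1}$ lines, and a ball is a union of $[n]$ lines. By (F3), a cross has fewer than $\sigma$ points in $G$, and so does a ball when $q\ge3$.

For $q=2$, a ball with singular centre has at most $2^{2n-2}<\sigma$ invertible points, by (F1). If the centre $Z$ is invertible, the invertible points are $Z$ and the products of $Z$ with transvections. Their number is
$$\sigma'=1+(2^n-1)(2^{n-1}-1)>\sigma .$$

It remains to treat the other maximal sets.

**Proposition 10.** *If $\mathcal A$ is contained in no star, cross or ball, then*
$$|\mathcal F|\le2q(q+1)\,gq^n+q^3(q+1)(q^2+2q+3).$$

*Proof.* Call a point of $\mathcal A$ *isolated* if it lies on no full line. By Lemma 3, any line contains at most $q^2$ isolated points.

**Step 1: the full left lines lie in one star.** If the left line through $A$ with direction $u$ is full, then Lemma 3 shows that
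$$C-A\text{ has rank at most }1\text{ modulo }u,\quad\text{for all }C\in\mathcal A.\tag{6}$$

Suppose two full left lines, through $A$ and $A'$, have independent directions $u,u'$. Applying (6) to every $C=A'+u'v$ gives $\operatorname{im}(A'-A)\subseteq\langle u,u'\rangle$. So the two lines meet in a point $Z$ and lie in a star $S$.

Any full left line with direction in $\langle u,u'\rangle$ meets one of these two lines, and so lies in $S$. A full left line with any other direction meets both lines. It meets $S$ at most once, so it passes through $Z$. Then $\dim W(Z)\ge3$, so no point of $\mathcal A$ is far from $Z$. This puts $\mathcal A$ in a ball, which is excluded.

Suppose instead that all full left lines have the same direction $u$. Modulo $u$ they become $(n-1)\times n$ matrices, and by (6) and (F2) these lie on a line. If they lie on a left line, the full lines lie in a star. Otherwise they determine a unique right line. By (6) and (F2), this line contains every $C\in\mathcal A$ modulo $u$. This puts $\mathcal A$ in a cross, which is excluded.

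By symmetry, the full right lines also lie in one star.

**Step 2: intersections with stars, crosses and balls.** In each case choose $C\in\mathcal A$ outside the set in question, and let $A\in\mathcal A$ lie inside it.

*Star.* We may assume that its first two rows are free. One of the fixed rows of $A-C$ is a nonzero vector $y$. The first two rows $v_1,v_2$ of $A-C$ satisfy $\lambda_1v_1+\lambda_2v_2=\lambda_3 y$ for some scalars with $(\lambda_1,\lambda_2)\ne0$. Up to scaling there are $q(q+1)$ such equations, and each defines a line. So the part of $\mathcal A$ in the star is covered by $q(q+1)$ lines, and contains at most $q^3(q+1)$ isolated points.

*Cross.* In suitable coordinates,
$$A-C=\begin{pmatrix}\lambda&v\\u&D\end{pmatrix},$$
where $D\ne0$ is fixed and $\lambda,u,v$ vary. If $\operatorname{rk}D=1$, then $u\in\operatorname{im}D$ or $v\in\operatorname{row}D$, which confines $A$ to $2q$ lines. If $\operatorname{rk}D=2$, then both conditions hold and $\lambda$ is determined by $u$ and $v$. In either case there are at most $q^4$ isolated points.

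*Ball with centre $Z$.* Put $Y=C-Z$ and $A=Z+uv$. If $\operatorname{rk}Y=2$, then (F1) confines $A$ to $2(q+1)$ lines. If $\operatorname{rk}Y=3$, then subtracting $uv$ must lower the rank of $Y$. This requires $u=Yw$, $v\in\operatorname{row}Y$ and $vw=1$, which leaves $q^2(q^2+q+1)$ matrices $uv$. In either case there are at most $q^2(q^2+q+1)$ isolated points.

**Step 3: $\mathcal A$ is covered by $2$ stars, $q+1$ crosses and $q(q+1)$ balls.** Since $\mathcal A$ lies in no ball, it contains a far pair. This step does not involve $G$, so we may assume that the pair is $0$ and $X=\operatorname{diag}(I_2,0)$. Write $C\in\mathcal A$ in corresponding blocks $C_{ij}$.

A rank-two matrix is determined by the rows and columns through an invertible $2\times2$ submatrix. Since $C\ne C-X$, it follows that $\operatorname{rk}C_{22}\le1$.

If $C_{22}\ne0$, choose one of its nonzero entries. Let $Y$ be the rank-one matrix that agrees with $C$ on the row and column of that entry, and put $Z=C-Y$. Gaussian elimination gives $\operatorname{rk}Z\le1$ and $\operatorname{rk}(Z-X)\le1$. So $C$ lies in a ball centred at one of the $q(q+1)$ common neighbours of $0$ and $X$.

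If $C_{22}=0$ and one of $C_{12},C_{21}$ vanishes, then $C$ lies in one of two fixed stars.

In the remaining case $C_{22}=0$ and both $C_{12}$ and $C_{21}$ have rank one, say $\operatorname{im}C_{12}=\langle u\rangle$ and $\operatorname{row}C_{21}=\langle v\rangle$. Since $C$ and $C-X$ have rank at most two, both $C_{11}$ and $C_{11}-I_2$ map $\ker v\le\mathbb F_q^2$ into $\langle u\rangle$. Hence $\ker v=\langle u\rangle$, and $C$ lies in the cross through $0$ with directions $u,v$. There are $q+1$ such crosses.

**Conclusion.** By Steps 1 and 2 and (F3), at most $2q(q+1)gq^n$ points of $\mathcal F$ are not isolated. By Steps 2 and 3, the number of isolated points is at most
$$2q^3(q+1)+(q+1)q^4+q^3(q+1)(q^2+q+1)=q^3(q+1)(q^2+2q+3).\qquad∎$$

For $q=2$, the bound in Proposition 10 is $6\cdot2^n+264$. This is less than $\sigma'$ for all $n\ge5$; at $n=5$ the comparison is $456<466$.

For $q\ge3$, the bound is less than $\sigma$ precisely when
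$$2+\frac{q^2+2q+3}{g\,q^{n-2}}<q^{n-3}(q-1).$$
Since $g\ge1/q$, this holds for $n\ge5$, and for $n=4$ with $q\ge4$. For $\mathrm{GL}(4,3)$ it reads $5<6$.

This settles $d=2$. Together with Sections 2, 5 and 6, it completes the proofs of Theorems 1 and 2. ∎
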